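\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Hom}{\operatorname{Hom}}

\title[The decomposition theorem in characteristic $p$]{On the decomposition theorem for \\ nef anti-canonical divisors \\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a version of the Cao--H\"oring structure theorem in positive characteristic. Let $X$ be a smooth projective variety with nef anti-canonical divisor. A rational fibration from $X$ to a non-uniruled variety, with strongly $F$-regular geometric generic fiber, is represented by an equidimensional isotrivial morphism whose base has numerically trivial canonical divisor. For equidimensional morphisms, it is enough that the general fibers be reduced, provided that we normalize them. Over $\overline{\mathbb F}_p$, an \'etale cover of $X$ is then universally homeomorphic to a product.
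\end{abstract}
\maketitle

\section{Introduction}

Varieties with nef anti-canonical divisor are expected to be built from rationally connected varieties and varieties with trivial canonical class. Over $\mathbb C$, Kawamata \cite{Kaw85} showed that the Albanese morphism is a fiber bundle when the canonical divisor is numerically trivial, and Cao \cite{Cao19} extended this to nef anti-canonical divisors. Koll\'ar--Larsen \cite{KL09} split Calabi--Yau varieties along maps to non-uniruled varieties. Cao--H\"oring \cite{CH19} proved that the maximal rationally connected fibration of a projective manifold with nef anti-canonical divisor is an everywhere defined fiber bundle over a Calabi--Yau base.

In positive characteristic, the case of an abelian base is now understood. It was studied in \cite{PZ19,Eji22,EP23,Eji23}, and under an $F$-regularity assumption on the fibers it gave Ejiri's abundance theorem for numerically trivial canonical divisors \cite{Eji22}. Fan--Zhang \cite{FZ26} removed that assumption by means of the Poincar\'e bundle. For other bases, the splitting theorems of \cite{PZ19,Eji23,Zha26} start from a morphism onto a smooth variety, with mildly singular fibers and nef \emph{relative} anti-canonical divisor. A map to a non-uniruled variety is not given in this form: it is only a rational map, its base may be singular, and the canonical divisor of the base is unknown. We prove the following theorem for such maps.

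\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $p>0$. Let $\Delta\ge0$ be a $\Q$-divisor such that $(X,\Delta)$ is strongly $F$-regular and $-(K_X+\Delta)$ is nef. Let $f:X\dashrightarrow Z$ be a separable dominant rational map to a non-uniruled normal projective variety, with $k(Z)$ algebraically closed in $k(X)$. Assume one of the following:
\begin{itemize}
\item[(a)] the geometric generic fiber $(X_{\overline\eta},\Delta|_{X_{\overline\eta}})$ is strongly $F$-regular;
\item[(b)] $f$ is an equidimensional morphism.
\end{itemize}
Then, after replacing $Z$ by a birational model in case {\rm(a)}, the following hold.
\begin{enumerate}
\item $f$ is an equidimensional morphism, $Z$ is $\Q$-factorial, and $K_Z\equiv0$.
\item The normalizations of the general fibers are isomorphic to a single variety $F$. There is an alteration $T\to Z$ such that the normalization of the main component of $X\times_ZT$ is an fppf locally trivial $F$-bundle over $T$.
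\item Suppose that $k=\overline{\mathbb F}_p$, or that {\rm(a)} holds and $K_X\equiv0$. Then there are a finite \'etale cover $X'\to X$ and a finite universal homeomorphism
$$F\times Z'\to X',$$
where $Z'$ is a non-uniruled $\Q$-factorial projective variety with $K_{Z'}\equiv0$.
\end{enumerate}
\end{thm}

We will see that $f$ is always proper over a dense open subset of $Z$, so $X_{\overline\eta}$ is projective. If $\Delta=0$, then (a) holds whenever the general fiber is smooth. In case (b) the general fiber may be non-normal. No ordinarity or $F$-splitting is assumed, $p$ is arbitrary, and resolution of singularities is not used. The base can really be singular: for $p\ne2$, divide the product of an elliptic curve and an ordinary abelian surface $S$ by a translation of order two times $-1$, and take $Z=S/\pm1$.

\begin{cor}\label{cor:MRC}
Let $X$ be a smooth projective variety over $k$ with $-K_X$ nef. Suppose that the general fiber of its maximal rationally chain connected fibration is smooth and separably rationally connected. Then this fibration is represented by an equidimensional morphism $X\to Z$ with $K_Z\equiv0$, and its general fibers are isomorphic to a single variety $F$. If $k=\overline{\mathbb F}_p$, then a finite \'etale cover of $X$ is universally homeomorphic to $F\times Z'$ with $K_{Z'}\equiv0$.
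\end{cor}

We do not treat inseparable maps, nor separable maps for which both (a) and (b) fail.

Let us outline the proof, taking $\Delta=0$ and pretending that $f$ is a morphism. Let $A$ be a very ample divisor on $X$ and let $d$ be the relative dimension. There is an ample $\Q$-divisor $\beta$ on $Z$ such that $(A-f^*\beta)^{d+1}$ vanishes over every curve. Put $L_t:=A-(1-t)f^*\beta$. The main point is that $L_0$ is non-negative on all curves meeting a very general fiber. Suppose that $L_t$ has this property for some $t>0$. A semipositivity argument over curves shows that $L_{t'}$ is big for some $t'<t$. This uses only one smooth point of the fiber, together with the pseudo-effectivity of $K_Z$. We then use a small multiple of a member of $|L_{t'}|_\Q$ as a boundary in order to lower $t$. In case (a) this is done with the relative Frobenius morphism. In case (b) we use adjunction from $X$ to a subvariety on which positivity fails, and contradict a bend-and-break theorem for singular varieties (Proposition~\ref{prop:psef}). Finally, we show that the direct images of the multiples of $L_0$ on the normalized family are numerically flat.

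\section{Preliminaries}

\subsection{Notation and conventions}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$. Varieties are integral. In the definition of uniruledness we allow inseparable maps. We write $T^e$ for the source of the $e$-th Frobenius morphism of $T$, and $Y^e\to Y\times_TT^e$ for the relative Frobenius morphism of $Y\to T$. Pullbacks of divisors are often denoted by the same letter. A morphism $C\to T$ is called a \emph{curve in $T$} if $C$ is a smooth projective curve and the morphism is non-constant.

A $\Q$-Weil divisor $D$ on a normal projective variety is \emph{pseudo-effective} if $D+H$ is $\Q$-linearly equivalent to an effective divisor for every ample $\Q$-divisor $H$. This property is preserved by birational push-forward. Whenever we speak of very general points, $k$ is uncountable. Then a $\Q$-Cartier divisor is pseudo-effective if and only if it is non-negative on all curves through a very general point (\cite{BDPP13}, \cite[Theorem~2.22]{FL17}).

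\begin{defn}
Let $h:V\to Z$ be a surjective morphism of projective varieties. A $\Q$-Cartier divisor $N$ on $V$ is \emph{horizontally nef} if it is non-negative on every curve whose image contains a very general point of $Z$.
\end{defn}

This condition is closed under limits. If it fails, then $N|_W$ is not big for some subvariety $W$ dominating $Z$. Indeed, let $k_0$ be a countable algebraically closed field of definition. Take an $N$-negative curve whose image lies in no proper subvariety of $Z$ defined over $k_0$, and let $W$ be the smallest subvariety defined over $k_0$ that contains it. No non-zero section of a multiple of $N|_W$ defined over $k_0$ vanishes on this curve, so there is no such section.

Let $\Gamma\ge0$ be a $\Q$-divisor on a normal variety $Y$. The pair $(Y,\Gamma)$ is \emph{strongly $F$-regular} at $y$ if, for every effective divisor $D$, the trace map
$$F^e_*\OO_Y\bigl((1-q)K_Y-\lceil(q-1)\Gamma\rceil-D\bigr)\to\OO_Y$$
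is surjective at $y$ for infinitely many $e$. This holds if $y$ is a smooth point and $\operatorname{mult}_y\Gamma<1$. A strongly $F$-regular pair remains so after adding a small multiple of an effective divisor. See \cite{HW02,SS10}.

\subsection{Alterations}

\begin{lem}\label{lem:model}
Every projective variety $V$ admits a birational morphism $V'\to V$ from a normal projective variety that has a finite surjective cover by a smooth variety. A normal variety with such a cover is $\Q$-factorial.
\end{lem}

\begin{proof}
By \cite[Theorem~7.3]{dJ96}, there is a smooth projective alteration $\widetilde V\to V$, with an action of a finite group $G$, such that $k(\widetilde V/G)$ is purely inseparable over $k(V)$. For $e\gg0$, the field $k(\widetilde V/G)^q$ lies in $k(V)$. Let $V'$ be the normalization in $k(V)$ of the corresponding Frobenius twist of $\widetilde V/G$. Then $\widetilde V/G\to V'$ is a finite homeomorphism, so $V'\dashrightarrow V$ is a morphism by normality. The last assertion follows by taking norms.
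\end{proof}

\begin{thm}[Reduced fiber theorem; \cite{BLR95}, {\cite[Theorem~3.5.5]{Tem10}}]\label{thm:reduced}
Let $Y\to S$ be a dominant morphism of varieties with geometrically integral generic fiber. Then there are an alteration $S'\to S$ and a finite birational modification of the main component of $Y\times_SS'$ that is flat over $S'$ with geometrically reduced fibers.
\end{thm}

A flat family with geometrically reduced fibers over a normal base is normal if its generic fiber is normal.

\subsection{Numerically flat vector bundles}

A vector bundle is \emph{numerically flat} if both it and its dual are nef.

\begin{thm}\label{thm:flat}
Let $T$ be a smooth projective variety of dimension $m$ with an ample divisor $H$.
\begin{enumerate}
\item Numerically flat bundles on $T$ are closed under tensor products, duals, kernels and cokernels.
\item Let $m\ge2$. A strongly $H$-semistable bundle with $c_1\equiv0$ satisfies $c_2\cdot H^{m-2}\ge0$, and it is numerically flat if equality holds.
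\item Let $\mathcal R$ be a graded $\OO_T$-algebra generated in degree one whose graded pieces are numerically flat. Let $F$ be a closed fiber of $\operatorname{Proj}\mathcal R\to T$. Then $\operatorname{Proj}\mathcal R$ is the $F$-bundle associated with a torsor under $\operatorname{Aut}(F,\OO_F(1))$. If $k=\overline{\mathbb F}_p$, then this torsor is trivialized by a finite surjective base change.
\end{enumerate}
\end{thm}

\begin{proof}
For (1) and (2), see \cite[Theorem~0.1]{Lan04} and \cite[\S5]{Lan11}. Numerically flat bundles form a neutral Tannakian category \cite{Lan11}, and the pieces of $\mathcal R$ lie in the subcategory generated by $\mathcal R_1$. Any two fiber functors on this subcategory are fppf locally isomorphic \cite[Theorem~3.2]{DM82}. This proves the first part of (3). Over $\overline{\mathbb F}_p$, the Frobenius pullbacks of $\mathcal R_1$ are bounded \cite{Lan04} and are defined over one finite field, so two of them are isomorphic. Hence $\mathcal R_1$ is trivial on a finite cover \cite{LS77}. On this cover the quotients $S^j\mathcal R_1\to\mathcal R_j$ are constant, since they have degree zero on all curves.
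\end{proof}

For related statements over $\mathbb C$, see \cite{HIM22}.

\begin{lem}\label{lem:almostnef}
Let $\mathcal E$ be a vector bundle on a smooth projective variety $T$. If $\mathcal E$ is numerically flat on every curve through a very general point, then it is numerically flat.
\end{lem}

\begin{proof}
We may assume $\dim T\ge2$. The hypothesis implies that $c_1(\mathcal E)\equiv0$ and that $\mathcal E$ is strongly semistable. By Theorem~\ref{thm:flat}(2), it suffices to show $c_2(\mathcal E)\le0$ on a very general complete intersection surface. So let $T$ be a surface. Let $r$ be the rank, let $\xi$ be the tautological class on $\PP(\mathcal E)$, and choose a very ample $H$ on $T$ with $\xi+H$ ample. We claim that every subvariety $W\subseteq\PP(\mathcal E)$ of dimension $j\ge1$ satisfies
$$\xi^j\cdot W+(r+1)\,\xi^{j-1}\cdot H\cdot W\ge0.$$
If $W$ does not dominate $T$, then $\xi^{j-1}\cdot H\cdot W\ge0$ and $H^2\cdot W=0$, so the claim follows from $(\xi+H)^j\cdot W\ge0$. If $W$ dominates $T$, then $\xi|_W$ is pseudo-effective. Thus $\xi\cdot W$ is a limit of effective cycles, and the claim follows by induction on $j$. For $W=\PP(\mathcal E)$ it reads $-c_2(\mathcal E)\ge0$.
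\end{proof}

\section{Canonical divisors of varieties over a non-uniruled base}

We need bend-and-break for curves that pass through singular points. The proof of the following estimate uses Drinfeld's finite-dimensional model for the deformations of an arc \cite{Dri02}.

\begin{prop}\label{prop:dim}
Let $V$ be a normal projective variety of dimension $m$, and let $\sigma:\widetilde V\to V$ be a finite surjective morphism from a smooth variety. There is a dense open subset $V^\circ\subseteq V$ with the following property. If $\tilde c:C\to\widetilde V$ is a curve of genus $g$ and the image of $c=\sigma\circ\tilde c$ meets $V^\circ$, then
$$\dim_{[c]}\Hom(C,V)\ge-\deg c^*K_V+m(1-g).$$
\end{prop}

\begin{proof}
By a general linear projection, choose a finite birational morphism
$$\nu:V\to V_0=\{\Phi=0\}\subset\PP^{m+1}$$
such that $(0:\dots:0:1)\notin V_0$ and the projection $\rho:V\to\PP^m$ from this point is separable. Let $\Phi'$ be the derivative of $\Phi$ in the last variable, and put $V^\circ:=\{\Phi'\ne0\}$. The morphism $V_0\to\PP^m$ is \'etale where $\Phi'\ne0$, and $K_V=\rho^*K_{\PP^m}+R$ with $R\ge0$ supported outside $V^\circ$.

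Fix $x\in C$ with $c(x)\notin V^\circ$, and a local parameter $t$ at $x$. Put
$$a:=\operatorname{ord}_x\Phi'(c),\qquad r:=\operatorname{ord}_x\tilde c^*\sigma^*R.$$
Take affine coordinates $u=(u_1,\dots,u_m)$ on $\PP^m$ around $\rho(c(x))$. Let $y$ be the remaining coordinate, and let $\varphi(u,y)$ and $\varphi'(u,y)$ be the dehomogenizations of $\Phi$ and $\Phi'$. Let $\mathcal U_x$ be the affine space of triples
$$(Q,u,y),\quad Q\in k[t]\text{ monic of degree }a,\quad u\in(k[t]/Q^2)^m,\quad y\in k[t]/Q.$$
It has dimension $2am+2a$. Let $\mathcal Y_x\subseteq\mathcal U_x$ be the closed subscheme defined by
$$\varphi'(u,y)\equiv0\bmod Q,\qquad\varphi(u,y)\equiv0\bmod Q^2.$$
Given the first condition, the second does not depend on the lift of $y$. The map $c$ and the polynomial $Q=t^a$ define a point $o_x\in\mathcal Y_x$. We first show that
\begin{equation}\label{eq:local}
\dim_{o_x}\mathcal Y_x\ge2am-r.
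\end{equation}

Take \'etale coordinates on $\widetilde V$ at $\tilde c(x)$. For $w\in k^m$, the formula $\tilde c(t)+sw$ defines a morphism $\gamma:\operatorname{Spec}k[[s,t]]\to\widetilde V$. The set $\sigma^{-1}(\operatorname{Sing}V)$ has codimension at least two. Hence the vectors by which $\tilde c$ can be translated so as to meet its image in $\mathbb A^m$ lie in a hypersurface. So for general $w$, the morphism $\sigma\gamma$ maps $\{s\ne0\}$ into the smooth locus of $V$. Let $Q\in k[[s]][t]$ be the Weierstrass polynomial of $\varphi'(\sigma\gamma)$. Then $(Q,\sigma\gamma)$ gives a $k[[s]]$-point of $\mathcal Y_x$ through $o_x$. It is enough to prove the bound at its geometric generic point, which is defined over $\kappa:=\overline{k((s))}$.

Consider the pairs consisting of a monic polynomial $Q$ of degree $a$ and a morphism from $\operatorname{Spec}\kappa[t]/Q^2$ to the smooth locus of our affine chart of $V$. They form a smooth scheme of dimension $a+2am$. The $a$ equations $\varphi'\equiv0\bmod Q$ cut out a subscheme of dimension at least $2am$ at every point, and this subscheme maps to $(\mathcal Y_x)_\kappa$. At $(Q,\sigma\gamma)$, the tangent space of the fiber lies in the kernel of the square matrix $d\rho$ over $\kappa[t]/Q^2$. This kernel has the same dimension as the cokernel. That is at most the degree over $k((s))$ of the divisor of $\det d\rho$ on $\operatorname{Spec}k[[s,t]][1/s]$. This degree is $r$, because $\gamma^*\sigma^*R$ is finite and flat of degree $r$ over $k[[s]]$. Thus \eqref{eq:local} holds.

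Let $\mathcal H$ be the completion of $\Hom(C,\PP^m)$ at $[\rho c]$. For each $x$ as above, adjoin formal parameters for the pair $(Q,y)$; this adds $2a$ dimensions. The resulting formal scheme maps to the completion of the smooth scheme $\prod_x\mathcal U_x$. Let $\mathcal Z$ be the preimage of $\prod_x\mathcal Y_x$. By \eqref{eq:local},
$$\dim\mathcal Z\ge\dim\mathcal H-\deg\tilde c^*\sigma^*R\ge-\deg c^*K_V+m(1-g).$$

Consider a point of $\mathcal Z$ with values in an Artin local ring $(S,\mathfrak m)$. Away from the points $x$, the morphism $u:C_S\to\PP^m$ has a unique lift to $V_0$ deforming $\nu c$, by \'etaleness. At $x$, lift $y$ to an element of $S[[t]]$ that reduces to the last coordinate of $\nu c$. Then $\varphi'(u,y)=Qw_1$ with $w_1$ a unit, and $\varphi(u,y)=Q^2w_0$ with $w_0\in\mathfrak m[[t]]$. Therefore
$$\varphi(u,y+Qz)=Q^2\bigl(w_0+w_1z+z^2(\cdots)\bigr)$$
has a zero $z\in\mathfrak m[[t]]$. By uniqueness, $y+Qz$ is the Laurent expansion of the \'etale lift. So that lift extends to a morphism $C_S\to V_0$. This morphism determines $u$, it determines $Q$ as the Weierstrass polynomial of $\varphi'$, and it determines $y$ modulo $Q$. Hence $\mathcal Z$ embeds into the completion of $\Hom(C,V_0)$ at $[\nu c]$.

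Finally, a family of morphisms $C\to V_0$ through $\nu c$ with normal irreducible parameter space lifts to the normalization $V$, and the lift of $\nu c$ is $c$. The assertion follows.
\end{proof}

\begin{prop}\label{prop:psef}
Let $k$ be uncountable. Let $h:V\to Z$ be a surjective morphism of normal projective varieties, with $Z$ non-uniruled and $m=\dim V$. Let $N$ be a horizontally nef $\Q$-Cartier divisor that has degree at least one on every curve contracted by $h$. Then $K_V+2mN$ is pseudo-effective. In particular, $K_Z$ is pseudo-effective.
\end{prop}

\begin{proof}
Take $V'\to V$ as in Lemma~\ref{lem:model}. It suffices to show that $K_{V'}+2mN$ is pseudo-effective. Suppose not. Then it is negative on a curve $c:C\to V'$ that passes through a very general point and lifts to the smooth cover. We may assume that $C$ has positive genus. Compose $c$ with a high power of the $k$-linear Frobenius morphism, which does not change the genus. Proposition~\ref{prop:dim} then gives
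$$\dim_{[c]}\Hom(C,V')>mb,\qquad b:=\lfloor2\deg c^*N\rfloor+1.$$
Hence there is a non-constant one-parameter family of morphisms $c_s:C\to V$ through $c$ that fixes the images of $b$ very general points of $C$.

The family $h\circ c_s$ is constant. Otherwise, Mori's bend-and-break \cite[Proposition~3.1]{Deb01} would give a rational curve through a very general point of $Z$. Let $S\subseteq V\times C$ be the closure of the surface swept out by the graphs of the $c_s$. The fibers of $S\to C$ are contracted by $h$, and every other curve on $S$ meets a very general fiber of $h$. So $N$ is nef on $S$.

By the Miyaoka--Mori inequality (\cite{MM86}, \cite[Proposition~3.5]{Deb01}), for each ample $\Q$-divisor $H$ on $S$ there is a rational curve $\Gamma\subset S$ with $H\cdot\Gamma\le2(H\cdot C)/b$. Taking $H$ to be $N$ plus a small ample divisor, we get $N\cdot\Gamma<1$. But $\Gamma$ lies in a fiber of $S\to C$, a contradiction. The last assertion is the case $V=Z$ and $N=0$.
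\end{proof}

\section{Proof of the main theorem}

The proof relies on three lemmas. The first compares relative canonical divisors under base change.

\begin{lem}\label{lem:basechange}
Let $g:Y\to S$ be a proper equidimensional morphism of normal varieties, and let $T\to S$ be a finite surjective morphism from a smooth variety. Let $B\ge0$ be a $\Q$-divisor such that $K_Y+B$ is $\Q$-Cartier. Let $U\subseteq Y\setminus\operatorname{Supp}B$ be a dense open subset, lying over the smooth locus of $S$, on which $g$ is smooth with geometrically irreducible fibers. Let $C\to T$ be a curve with $U_C\ne\emptyset$, and let $Y'$ be the normalization of the closure of $U_C$ in $Y\times_SC$. Then
$$K_{Y'/C}+B'\sim_\Q(K_Y+B-g^*K_S)|_{Y'}$$
for a $\Q$-divisor $B'\ge0$ disjoint from $U_C$.
\end{lem}

\begin{proof}
First let $S$ be smooth, and allow any smooth variety $S'$ over $S$ in place of $C$. The identification of relative canonical sheaves on $U_{S'}$ defines $B'$, and its effectivity is local on $S'$. Replacing $S$ by $S\times S'$, we may assume that $S'\to S$ is a closed immersion. By induction, we may assume that $S'$ is a smooth divisor. Then $g^*S'=W+W'$, where $W$ is the closure of $U_{S'}$ and $W'\ge0$. The divisor $B'$ is the different of $W'+B$ on the normalization of $W$, which is effective \cite[4.2 and 4.5]{Kol13}.

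In general, apply this case to $T\to S$ over the smooth locus of $S$. By equidimensionality, the omitted set has codimension at least two, so the relation holds on the whole normalized base change to $T$. Then apply the smooth case to $C\to T$.
\end{proof}

The second lemma is a form of the semipositivity argument of Patakfalvi \cite{Pat14}, combined with the generation argument of Musta\c t\u a--Schwede \cite{MS14}. Let $h:Y\to T$ be a surjective morphism of normal projective varieties whose geometric generic fiber $\overline Y$ is a normal variety. Let $M$ be a Cartier divisor and $\Gamma\ge0$ a $\Q$-divisor on $Y$. The images of the trace maps
$$H^0\bigl(\overline Y,(qM+(1-q)K_Y-\lfloor q\Gamma\rfloor)|_{\overline Y}\bigr)\to H^0(\overline Y,M)$$
decrease with $e$. We denote their stable value by $S(M,\Gamma)$. For every Cartier divisor $M'$ we have
\begin{equation}\label{eq:ideal}
H^0(\overline Y,M')\cdot S(M,\Gamma)\subseteq S(M+M',\Gamma).
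\end{equation}

\begin{lem}\label{lem:trace}
Let $T^\circ$ be the largest smooth open subset of $T$ over which $h$ is flat.
\begin{enumerate}
\item Suppose that $M-K_Y-\Gamma-h^*\Theta$ is ample for a $\Q$-Cartier divisor $\Theta$ on $T$. Then, for $e\gg0$, the space $S(M,\Gamma)$ is spanned by sections of $M-\lfloor q(\Theta+K_T)\rfloor$ on $Y\times_T(T^\circ)^e$. Here the second divisor is pulled back from $(T^\circ)^e$.
\item Let $x\in\overline Y$ be a closed point at which $(\overline Y,\Gamma|_{\overline Y})$ is strongly $F$-regular. Let $A$ be a Cartier divisor on $\overline Y$ with sections $s_0,\dots,s_n$ such that $s_0(x)\ne0$ and $s_1/s_0,\dots,s_n/s_0$ generate $\mathfrak m_x$. If $(M-K_Y-\Gamma)|_{\overline Y}-nA$ is ample, then some element of $S(M,\Gamma)$ does not vanish at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Over $T^\circ$, the trace of $Y^e\to Y\times_TT^e$ sends sections of
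$$qM+(1-q)K_{Y/T}-\lfloor q\Gamma\rfloor-h^*\lfloor q(\Theta+K_T)\rfloor$$
to sections of $M-\lfloor q(\Theta+K_T)\rfloor$. This map is defined by duality on the Gorenstein locus, and it extends because the target is $S_2$. On $\overline Y$ it is the trace map above. The displayed divisor equals
$$q(M-K_Y-\Gamma-h^*\Theta)+K_{Y/T}+\{q\Gamma\}+h^*\{q\Theta\}.$$
This is a large multiple of an ample Cartier divisor plus one of finitely many Weil divisors. So it is globally generated for $e\gg0$, and (1) follows.

(2) Let $\mathcal F_e$ be the sheaf on $\overline Y$ to whose sections the $e$-th trace is applied. For $e\gg0$, the sheaf $\mathcal F_e(-nqA)$ is globally generated. Multiplying by the monomials of degree $nq$ in the $s_i$, we see that $H^0(\mathcal F_e)$ surjects onto $\mathcal F_e/\mathfrak m_x^{[q]}\mathcal F_e$. The trace sends $\mathfrak m_x^{[q]}\mathcal F_e$ into $\mathfrak m_x\OO(M)$, and it is surjective at $x$ for infinitely many $e$. This proves (2).
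\end{proof}

The third lemma is a variant of Schwede's $F$-adjunction \cite{Sch09}. We do not need the subvariety to be an $F$-pure center.

\begin{lem}\label{lem:adj}
Let $(X,\Gamma)$ be a strongly $F$-regular pair with $X$ smooth and projective, and let $A$ be a very ample divisor. Let $V\subseteq X$ be a subvariety with normalization $V^\nu$. Let $G$ be a $\Q$-divisor that is big on every subvariety strictly containing $V$. Then for every rational $\theta>0$ there is a rational $c\ge0$ such that
$$(K_X+\Gamma+cG+\theta A)|_{V^\nu}-K_{V^\nu}$$
is $\Q$-linearly equivalent to an effective divisor.
\end{lem}

\begin{proof}
We may assume that $G$ is integral. Put $\Lambda_e:=(q-1)K_X+\lceil(q-1)\Gamma\rceil$. Call a subvariety $W\supseteq V$ \emph{admissible} if there is a $b\ge0$ with the following property: for infinitely many $e$, there are an integer $a\ge0$ and a non-zero $\OO_X$-linear map
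$$\psi:F^e_*\OO_W(-\Lambda_e-aG-bA)\to\OO_V.$$
By strong $F$-regularity, $X$ is admissible. Let $W$ be a minimal admissible subvariety, and suppose $W\ne V$.

Since $G|_W$ is big, some multiple of it has a non-zero section $s$ vanishing on $V$. Fix ideals $\mathfrak p_1,\dots,\mathfrak p_N$ of proper subvarieties of $W$ whose product lies in the ideal $(s)$. Fix also $b_0$ such that each $\mathfrak p_i(b_0A)$ is globally generated. Given $\psi$, we have $\psi(s^q\,\cdot)=0$. Replacing $\psi$ by the last non-zero map $\psi(s^j\,\cdot)$, which only changes $a$, we may assume that $\psi$ kills $(s)$. Let $i$ be minimal such that $\psi$ kills $\mathfrak p_1\cdots\mathfrak p_i$. There is a global section $u$ of $\mathfrak p_1\cdots\mathfrak p_{i-1}(Nb_0A)$ with $\psi(u\,\cdot)\ne0$. This map factors through the subvariety defined by $\mathfrak p_i$, which must therefore contain $V$. Some $i$ occurs for infinitely many $e$, which contradicts the minimality of $W$.

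Thus $V$ is admissible. Multiplying by a fixed non-zero section of a twist of the conductor, which only changes $b$, we obtain non-zero maps of the same form on $V^\nu$. By duality,
$$(1-q)K_{V^\nu}+(\Lambda_e+aG+bA)|_{V^\nu}$$
has a non-zero section. Divide by $q-1$ and take $e$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $n:=\dim X$ and $d:=n-\dim Z$. In Steps~\ref{step:setup}--\ref{step:curve} we extend $k$ so that it is uncountable. This affects neither the hypotheses nor assertion (1). If $\dim Z=0$, there is nothing to prove. If $d=0$, we take $Z=X$; then $K_X\equiv0$, since $K_X$ and $-K_X$ are pseudo-effective by Proposition~\ref{prop:psef}. So we assume $0<d<n$.

\begin{step}\label{step:setup}
We choose models and fix notation.

Consider the normalized graph of $f$. Since $X$ is smooth, its exceptional locus over $X$ is a union of divisors, each of which is covered by rational curves contracted in $X$ \cite[VI.1.2 and VI.1.5]{Kol96}. These curves are not contracted in $Z$. As $Z$ is not uniruled, no exceptional divisor dominates $Z$. Hence $f$ is proper over a dense open subset of $Z$. Its generic fiber $X_\eta$ is geometrically integral.

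Fix a very ample divisor $A$ on $X$, and let $v$ be the degree of a general fiber. The Chow forms of the general fibers define a generically injective rational map $\mathrm{Ch}$ from $Z$ to a projective space. We replace $Z$ by the normalization in $k(Z)$ of the closure of its image. In case (b) this does not change $Z$. Indeed, only finitely many cycles of degree $v$ are supported on a given fiber, so $\mathrm{Ch}$ is a morphism by Zariski's main theorem, and it is injective. Put
$$\beta:=\frac1{(d+1)v}\,\mathrm{Ch}^*\OO(1).$$
This is an ample $\Q$-divisor on $Z$.

Take $Z_1\to Z$ as in Lemma~\ref{lem:model}, with a smooth finite cover $T_1\to Z_1$. Let $X_1$ be the normalized graph of $X\dashrightarrow Z_1$, with projections $\pi:X_1\to X$ and $g:X_1\to Z_1$. Each fiber of $g$ maps finitely into the support of a $d$-cycle. So $g$ is equidimensional and $A$ is $g$-ample. As above, no $\pi$-exceptional divisor dominates $Z_1$. Put $B:=\pi_*g^*\beta$. Since $\beta$ is semi-ample, $\pi^*B=g^*\beta+E$ with $E\ge0$ exceptional. For rational $t\in[0,1]$, put
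$$G_t:=A-(1-t)B,\qquad L_t:=\pi^*A-(1-t)g^*\beta=\pi^*G_t+(1-t)E.$$
In case (b), we have $E=0$.

For a curve $C\to Z$ through a very general point, let $h:Y_C\to C$ be the normalization of the closure in $X\times C$ of the pulled-back family of general fibers. Let $\Sigma$ be the class of a fiber of $h$, and put $b:=\deg_C\beta$. By the definition of the Chow form,
\begin{equation}\label{eq:chow}
A^{d+1}\cdot Y_C=(d+1)vb.
\end{equation}
If $L_t$ is horizontally nef, then $A-(1-t)b\Sigma$ is nef on $Y_C$. By Theorem~\ref{thm:reduced}, after replacing $C$ by a finite cover, $h$ has reduced fibers and normal geometric generic fiber $\overline Y$. We always assume this. The formation of $Y_C$ then commutes with further finite covers.
\end{step}

\begin{step}\label{step:big}
Put $l:=n+1$ and $\delta:=1/(4vl)$. We show that if $t>0$ and $L_t$ is horizontally nef, then $G_{(1-\delta)t}$ is pseudo-effective.

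Since $X$ is smooth, there is a $\pi$-exceptional Cartier divisor $E_1\ge K_{X_1/X}$. It suffices to prove
\begin{equation}\label{eq:gain}
\deg c^*(lA+E_1)\ge l(1-t+\delta t)\,b
\end{equation}
for every curve $c:C\to X_1$ through a very general point, where $b=\deg c^*\beta$. Indeed, $L_{(1-\delta)t}+E_1/l$ is then pseudo-effective, and we push it forward to $X$.

We may assume that $b>0$ and that $C$ maps to $T_1$. The curve $c$ defines a section of $Y:=Y_C\to C$. The corresponding point $x\in\overline Y$ is smooth, and the map from $\overline Y$ to $X$ is an immersion at $x$. By Lemma~\ref{lem:basechange},
$$K_{Y/C}+B'\sim_\Q K_X+E_1-K_{Z_1},$$
where $B'\ge0$ does not contain $x$.

The divisor $N:=A-(1-t)b\Sigma$ is nef, and $N^{d+1}=(d+1)vtb$ by \eqref{eq:chow}. By Siu's inequality, $N-\frac{tb}2\Sigma$ is big. Let $D$ be an effective $\Q$-Cartier divisor in this class. Its restriction to $\overline Y$ has degree $v$, so its multiplicity at $x$ is at most $v$. Put
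$$\varepsilon:=\frac1{2v},\qquad\Gamma:=B'+\Delta+\varepsilon D,\qquad M:=lA+E_1.$$
Then $\Gamma|_{\overline Y}$ has multiplicity at most $1/2$ at $x$, and
$$M-K_{Y/C}-\Gamma\equiv(l-\varepsilon)N-(K_X+\Delta)+K_{Z_1}+l(1-t+\delta t)b\,\Sigma.$$
By Proposition~\ref{prop:psef}, $\deg_CK_{Z_1}\ge0$. So $M-K_{Y/C}-\Gamma-b'\Sigma$ is ample for every rational $b'<l(1-t+\delta t)b$. By Lemma~\ref{lem:trace}(2), $S(M,\Gamma)$ does not vanish at $x$. Restricting the sections given by Lemma~\ref{lem:trace}(1) to $c$, we get $q\deg c^*M\ge\lfloor qb'\rfloor$ for $e\gg0$. This proves \eqref{eq:gain}.
\end{step}

\begin{step}\label{step:a}
We show that $L_0$ is horizontally nef in case (a).

Let $\mathcal T$ be the set of rational $t\in(0,1]$ such that the stable base locus of $G_t$ does not meet $X_\eta$. It is an interval containing a neighborhood of $1$, and $L_t$ is horizontally nef for $t\in\mathcal T$. Suppose that $t_0:=\inf\mathcal T>0$. Since $G_1$ is ample, Step~\ref{step:big} gives a rational $t'\in(0,t_0)$ such that $G_{t'}$ is big. Choose $0\le D\sim_\Q G_{t'}$, and a rational $\varepsilon\in(0,1)$ such that $(X_{\overline\eta},\Delta+\varepsilon D)$ is strongly $F$-regular. Then choose $t\in\mathcal T$ with $t>t_0$ so close to $t_0$ that
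$$t'':=\frac{(l-\varepsilon)t+\varepsilon t'}{l}<t_0.$$

The divisor $G_t$ is a positive combination of $A$ and some $G_{t_1}$ with $t_1\in\mathcal T$. Hence there is a normal projective birational model $\mu:Y\to X$, dominating $X_1$ and with the same generic fiber over $Z_1$, such that $\mu^*G_t\sim_\Q P+N$. Here $P$ is ample, and $N\ge0$ does not dominate $Z_1$. Let $h:Y\to Z_1$ be the projection. Write $\mu^*B=h^*\beta+E_Y$, and choose a $\mu$-exceptional Cartier divisor $E'\ge K_{Y/X}$. Put $M:=lA+E'$, $\Theta:=l(1-t'')\beta$, and
$$\Gamma:=\mu^*(\Delta+\varepsilon D)+(l-\varepsilon)N+(E'-K_{Y/X})+l(1-t'')E_Y.$$
Then
$$M-K_Y-\Gamma-h^*\Theta\sim_\Q(l-\varepsilon)P-\mu^*(K_X+\Delta)$$
is ample. By Lemma~\ref{lem:trace}(2), $S(M,\Gamma)$ has no base point. Pull back the sections given by Lemma~\ref{lem:trace}(1) along the relative Frobenius morphism. We obtain sections of $qM-h^*\lfloor q(\Theta+K_{Z_1})\rfloor$ over $Z_1^\circ$ with no common zero on the generic fiber. Since $g$ is equidimensional, the generic point of every prime divisor of $X$ lies over $Z_1^\circ$. Thus these sections define sections on $X$ of
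$$qlA-\pi_*g^*\lfloor q(\Theta+K_{Z_1})\rfloor.$$

Let $\theta>0$ be rational. By Proposition~\ref{prop:psef}, $K_{Z_1}+l\theta\beta$ is big. So $\lfloor q(\Theta+K_{Z_1})\rfloor-q(\Theta-l\theta\beta)$ is big for $e\gg0$. Adding an effective divisor in this class, we see that $t''+\theta\in\mathcal T$ for small $\theta$. This contradicts $t''<t_0$. Hence $t_0=0$.
\end{step}

\begin{step}\label{step:b}
We show that $L_0$ is horizontally nef in case (b).

Here $L_t=\pi^*G_t$, so we work on $X$. Let $t_0$ be the infimum of those $t\in(0,1]$ for which $G_t$ is horizontally nef, and suppose $t_0>0$. As before, there are a rational $t'\in(0,t_0)$ and a divisor $0\le D\sim_\Q G_{t'}$. Choose a rational $\varepsilon>0$ such that $(X,\Delta+\varepsilon D)$ is strongly $F$-regular. Choose rational numbers $t''<t_0<t$ close to $t_0$, and a small rational $\theta>0$, such that
\begin{equation}\label{eq:choice}
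2n(t-t'')+\theta(1-t'')<\varepsilon(t''-t').
\end{equation}

Since $G_{t''}$ is not horizontally nef, there is a subvariety $V$ dominating $Z$ on which it is not big. Take $V$ maximal, and put $m:=\dim V$. By Lemma~\ref{lem:adj}, for some $c\ge0$ the divisor
$$(K_X+\Delta+\varepsilon G_{t'}+cG_{t''}+\theta G_1)|_{V^\nu}-K_{V^\nu}$$
is pseudo-effective. On curves contracted by $f$, the divisor $G_t$ has the same degree as $A$. So $K_{V^\nu}+2mG_t$ is pseudo-effective by Proposition~\ref{prop:psef}. Adding these two divisors and the nef divisor $-(K_X+\Delta)$, we find that
$$\varepsilon G_{t'}+cG_{t''}+\theta G_1+2mG_t$$
is pseudo-effective on $V^\nu$. By \eqref{eq:choice}, it is a positive multiple of $G_u$ for some $u<t''$. But $G_{t''}$ is a positive combination of $G_u$ and $A$, so it is big on $V$. This is a contradiction.
\end{step}

\begin{step}\label{step:morphism}
We prove that $f:X\dashrightarrow Z$ is an equidimensional morphism.

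By Steps~\ref{step:big}--\ref{step:b}, $L_0$ is horizontally nef and $\pi^*G_0=L_0-E$ is pseudo-effective. Let $H$ be very ample on $Z_1$, and put
$$\gamma:=L_0^d\cdot g^*H^{\dim Z-1}.$$
Since $L_0$ is nef over a very general complete intersection curve, $\gamma$ is non-negative on effective divisors. By \eqref{eq:chow}, $L_0\cdot\gamma=0$. Hence $E\cdot\gamma\le0$. On the other hand, every component of $E$ maps onto a divisor of $Z_1$ with $d$-dimensional fibers, and $L_0$ is $g$-ample. So $\gamma$ is positive on each component, and therefore $E=0$.

Thus $g^*\beta=\pi^*B$. As $\beta$ is ample on $Z$, the morphism $X_1\to Z$ contracts every fiber of $\pi$, so it factors through $X$. The fibers of $f$ lie in supports of $d$-cycles, so $f$ is equidimensional. A complete intersection $T_0\subseteq X$ of $d$ general hypersurfaces of large degree is smooth and finite over $Z$. Hence $Z$ is $\Q$-factorial.
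\end{step}

\begin{step}\label{step:curve}
Let $C\to Z$ be a curve through a very general point. After a finite cover, we assume that it factors through $T_0$ and that $b$ is an integer. Put $L:=A-b\Sigma$ on $Y=Y_C$, where $\Sigma$ is now a fixed fiber. We show that $\deg_CK_Z=0$ and that $\mathcal R_j:=h_*\OO_Y(jL)$ is numerically flat for every $j\ge1$.

The divisor $L$ is nef and $L^{d+1}=0$. Suppose that $\mathcal R_j$ had a line subbundle of degree $a>0$ on some finite cover of $C$. Then $jL-a\Sigma$ would be numerically effective, although its intersection with $L^d$ is negative. Hence $\mathcal R_j^\vee$ is nef.

By Lemma~\ref{lem:basechange} applied to $f$, we have $K_{Y/C}+B'\sim_\Q K_X-K_Z$ with $B'\ge0$. Put $\Gamma:=B'+\Delta$. Then
$$jL-K_{Y/C}-\Gamma\sim_\Q jL-(K_X+\Delta)+K_Z.$$
Let $R:=\bigoplus_jH^0(\overline Y,jL)$, which is a normal domain, and put $I_j:=S(jL,\Gamma)$. By \eqref{eq:ideal}, $I:=\bigoplus_{j\ge l}I_j$ is an ideal of $R$. By Lemma~\ref{lem:trace}(2) at a general point, $I_l\ne0$.

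After a Frobenius base change depending on $j$, the space $I_j$ is the geometric generic fiber of a subbundle $\mathcal I_j\subseteq\mathcal R_j$. Such base changes preserve the normality of $Y$ and commute with the formation of $\mathcal R_j$, so we make them freely. By Lemma~\ref{lem:trace}(1), the $\Q$-twist of $\mathcal I_j$ by $-K_Z$ is nef. Since $\deg_CK_Z\ge0$ and $\mathcal R_j^\vee$ is nef, it follows that $\deg_CK_Z=0$ and that every $\mathcal I_j$ is numerically flat. As $K_Z$ is pseudo-effective, we obtain $K_Z\equiv0$. This completes the proof of (1).

It remains to pass from $\mathcal I$ to $\mathcal R$. Fix $j$. For $N\ge l$, let $\mathcal H_N$ be the kernel of
$$\bigoplus_{l\le i\le N}\mathcal Hom(\mathcal I_i,\mathcal I_{i+j})\longrightarrow\bigoplus_{l\le i,i'\le N}\mathcal Hom(\mathcal I_i\otimes\mathcal I_{i'},\mathcal I_{i+i'+j}),$$
where $(\phi_i)$ is sent to the maps $w\otimes w'\mapsto\phi_i(w)w'-w\phi_{i'}(w')$. It is numerically flat by Theorem~\ref{thm:flat}(1). Its local sections are the rational sections $x$ of $jL$ with $x\mathcal I_i\subseteq\mathcal I_{i+j}$ for $l\le i\le N$. Thus
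$$\mathcal R_j\subseteq\mathcal H_{N+1}\subseteq\mathcal H_N.$$
The ranks of the $\mathcal H_N$ stabilize. An inclusion of bundles of the same rank and degree is an equality, so the $\mathcal H_N$ stabilize. Let $x$ be a local section of the stable value, and let $w\ne0$ be a local section of $\mathcal I_l$. Then $x^aw$ is regular for all $a\ge0$. Since $Y$ is normal, $x$ has no pole. Hence $\mathcal R_j=\mathcal H_N$ for $N\gg0$, and $\mathcal R_j$ is numerically flat.
\end{step}

\begin{step}\label{step:bundle}
We prove (2), working again over the original field.

By Theorem~\ref{thm:reduced} and \cite{dJ96}, there is a smooth projective alteration $T\to Z$ with the following property. The normalization $h:Y\to T$ of the main component of $X\times_ZT$ is flat, with reduced fibers and normal geometric generic fiber. Take $j$ large and divisible, and put
$$\mathcal R:=\bigoplus_{i\ge0}h_*\OO_Y\bigl(ij(A-\beta)\bigr).$$
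This algebra is generated in degree one, and its pieces are vector bundles whose formation commutes with base change. Over an uncountable extension of $k$, we have $Y\times_TC=Y_C$ for every curve $C\to T$ through a very general point. By Step~\ref{step:curve} and Lemma~\ref{lem:almostnef}, the pieces of $\mathcal R$ are numerically flat. Now (2) follows from Theorem~\ref{thm:flat}(3).
\end{step}

\begin{step}
We prove (3).

We first show that the torsor of Step~\ref{step:bundle} becomes trivial on a finite cover of $T$. If $k=\overline{\mathbb F}_p$, this is part of Theorem~\ref{thm:flat}(3). Suppose that (a) holds and $K_X\equiv0$. Then $F$ is Gorenstein and strongly $F$-regular, hence canonical \cite{HW02}, and $K_F\equiv0$. So $F$ is not ruled. By Rosenlicht's cross-section theorem \cite{Ros56}, neither $\mathbb G_a$ nor $\mathbb G_m$ acts non-trivially on $F$. Thus the affine group scheme $\operatorname{Aut}(F,\OO_F(1))$ is finite, and the torsor is itself finite over $T$.

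So we may assume that $Y=F\times T$ with $T$ normal, and that $jA$ is the sum of $\OO_F(1)$ and a divisor from $T$. That divisor is numerically equivalent to $j\beta$, by \eqref{eq:chow}. Hence $F\times T\to X$ factors through the Stein factorization of $T\to Z$, and we may assume that $T\to Z$ is finite. Enlarging $T$, we may also assume that $k(T)/k(Z)$ is a normal extension. Let $G$ be its automorphism group.

The variety $F\times T$ is the normalization of $X$ in $k(X)k(T)$. So $G$ acts on it, compatibly with the action on $T$, and preserves $A$. Every morphism from $T$ to the affine scheme $\operatorname{Aut}(F,\OO_F(1))$ is constant, so the action is diagonal. Dividing $T$ by the kernel of $G\to\operatorname{Aut}F$, we may assume that $G$ acts faithfully on both factors.

Let $K$ be the separable closure of $k(Z)$ in $k(T)$. Let $X'$ and $Z''$ be the normalizations of $X$ in $k(X)K$ and of $Z$ in $K$, respectively. Then $X'\to X$ is Galois with group $G$, and $F\times T\to X'$ is an equivariant finite universal homeomorphism. The fixed locus of each non-trivial element of $G$ has codimension at least two. Hence $X'\to X$ is \'etale in codimension one, and it is \'etale by purity of the branch locus.

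The morphism $X'\to Z''$ satisfies the assumptions of case (b). By (1), $Z''$ is $\Q$-factorial and $K_{Z''}\equiv0$. Finally, $T\to Z''$ is purely inseparable, so some Frobenius twist $Z'$ of $Z''$ admits a finite universal homeomorphism onto $T$. The composite $F\times Z'\to X'$ has the required properties. \qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MRC}]
A family over a curve whose general fiber is smooth, projective and separably rationally connected has a section \cite{dJS03}. So, over an uncountable extension of $k$, a rational curve through a very general point of the base would lift to $X$. This contradicts the maximality of the fibration. Hence the base is not uniruled, and case (a) of Theorem~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{BDPP13}
\bibitem[BLR95]{BLR95} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. 119 (1995).
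\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[Cao19]{Cao19} J.~Cao, \emph{Albanese maps of projective manifolds with nef anticanonical bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[CH19]{CH19} J.~Cao and A.~H\"oring, \emph{A decomposition theorem for projective manifolds with nef anticanonical bundle}, J. Algebraic Geom. 28 (2019).
\bibitem[Deb01]{Deb01} O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.
\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[dJS03]{dJS03} A.~J.~de Jong and J.~Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. 125 (2003).
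\bibitem[DM82]{DM82} P.~Deligne and J.~Milne, \emph{Tannakian categories}, in Lecture Notes in Math. 900, Springer, 1982.
\bibitem[Dri02]{Dri02} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, preprint, 2002.
\bibitem[Eji22]{Eji22} S.~Ejiri, \emph{On the abundance theorem for numerically trivial canonical divisors in positive characteristic}, arXiv:2102.03968.
\bibitem[Eji23]{Eji23} S.~Ejiri, \emph{Splitting of algebraic fiber spaces with nef relative anti-canonical divisor and decomposition of $F$-split varieties}, preprint, 2023.
\bibitem[EP23]{EP23} S.~Ejiri and Zs.~Patakfalvi, \emph{The Demailly--Peternell--Schneider conjecture is true in positive characteristic}, preprint, 2023.
\bibitem[FZ26]{FZ26} J.~Fan and L.~Zhang, \emph{The structure of varieties with nef anticanonical divisor in positive characteristic}, arXiv:2611.19691.
\bibitem[FL17]{FL17} M.~Fulger and B.~Lehmann, \emph{Zariski decompositions of numerical cycle classes}, J. Algebraic Geom. 26 (2017).
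\bibitem[HW02]{HW02} N.~Hara and K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).
\bibitem[HIM22]{HIM22} G.~Hosono, M.~Iwai and S.~Matsumura, \emph{On projective manifolds with pseudo-effective tangent bundle}, arXiv:1908.06421.
\bibitem[Kaw85]{Kaw85} Y.~Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. 363 (1985).
\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[KL09]{KL09} J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, in Progr. Math. 270, Birkh\"auser, 2009.
\bibitem[LS77]{LS77} H.~Lange and U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977).
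\bibitem[Lan04]{Lan04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Lan11]{Lan11} A.~Langer, \emph{On the S-fundamental group scheme}, Ann. Inst. Fourier 61 (2011).
\bibitem[MM86]{MM86} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).
\bibitem[MS14]{MS14} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).
\bibitem[Pat14]{Pat14} Zs.~Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem[PZ19]{PZ19} Zs.~Patakfalvi and M.~Zdanowicz, \emph{The weak Beauville--Bogomolov decomposition in characteristic $p\ge0$}, arXiv:1912.12742.
\bibitem[Ros56]{Ros56} M.~Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. 78 (1956).
\bibitem[Sch09]{Sch09} K.~Schwede, \emph{$F$-adjunction}, Algebra Number Theory 3 (2009).
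\bibitem[SS10]{SS10} K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).
\bibitem[Tem10]{Tem10} M.~Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010).
\bibitem[Zha26]{Zha26} Y.~Zhang, \emph{A criterion for associated bundles and the weak Beauville--Bogomolov decomposition}, arXiv:2608.10219.
\end{thebibliography}

\end{document}
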